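\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title[Absence of the planar Bragg glass]{Absence of the two-dimensional Bragg glass at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dislocations destroy the elastic glass phase of the two-dimensional discrete Gaussian model on a random substrate, at every positive temperature and for every finite core energy. First, in a typical sample of side $L$, the configurations with one widely separated pair of dislocations outweigh those with none by a factor of order at least $L^2$. This holds even at temperatures where the Kosterlitz--Thouless estimate predicts that dislocations are bound. Second, when arbitrarily many dislocations are allowed, truncated correlations decay exponentially and the tempered Gibbs state is unique. Third, the logarithmic interaction between test dislocations is replaced by an exponentially decaying one, so the elastic stiffness vanishes. The results concern infinitely strong pinning and dislocations with elementary Burgers vector.
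\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
A periodic elastic medium, such as a lattice of flux lines or a charge density wave, loses its crystalline order when it is pinned by impurities. If dislocations are forbidden, it is expected to form a glass that retains a finite elastic stiffness, called the Bragg glass \cite{nattermann,gl}. The two-dimensional theory goes back to Cardy and Ostlund \cite{co} and Toner and DiVincenzo \cite{td}.

Whether this phase survives when dislocations are allowed is a separate question. In two dimensions the accepted answer is that it does not, however costly the core of a dislocation may be. The evidence consists of scaling and renormalization arguments \cite{zlf,lg} and of ground state computations in strongly pinned lattice models \cite{zlf,middleton,pr}.

Rigorous work has addressed neighboring questions. Aizenman and Wehr \cite{aw} excluded spontaneous magnetization for continuous spins in a random field in low dimensions, and Dario, Harel and Peled \cite{dhp} made this quantitative. Neither result rules out a stiff phase with algebraic correlations. For the model without dislocations, Garban and Sep\'ulveda \cite{gs} proved logarithmic delocalization at high temperature. We know of no published proof that dislocations destroy the low temperature phase. In this paper we give one for the strongly pinned model, at all positive temperatures.

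\subsection{Instability to a single pair of dislocations}\label{pairsec}
Direct each edge of $\zz^2$ in the positive coordinate direction. For a function $d$ on vertices and an edge $e$ from $x$ to $y$, let $(\nabla d)_e=d_y-d_x$. For a function $n$ on edges, let $(\curl n)_a$ be its counterclockwise circulation around the plaquette $a$.

The \emph{substrate} is a collection $(d_x)$ of independent uniform random variables on $[0,1)$. We write $\pp$ and $\ee$ for probability and expectation over the substrate. In the discrete Gaussian model on this substrate, the height $h_x$ takes values in $d_x+\zz$ and the energy is $\frac12\sum_e(\nabla h)_e^2$. This is the random-phase sine-Gordon model at infinite coupling. To allow dislocations, write $\nabla h=n+\nabla d$ and drop the requirement that the integer field $n$ be a gradient. The Hamiltonian becomes
\begin{equation}\label{ham}
H(n)=\frac12\sum_e\bigl(n_e+(\nabla d)_e\bigr)^2+E_c\sum_a(\curl n)_a^2 .
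\end{equation}
The integer $(\curl n)_a$ is the Burgers charge at $a$, and $E_c>0$ is the core energy. The case $E_c=\infty$ is the \emph{elastic model}. Throughout, $\beta\in(0,\infty)$ is the inverse temperature.

The classical test of stability, due to Kosterlitz and Thouless \cite{kt}, compares the weight of one widely separated pair of dislocations with the weight of none. We apply it on the vertex set $\{0,\ldots,L\}\times\{1,\ldots,L\}$, with the top and bottom sides free and the left and right sides clamped. Clamping means that $d=0$ on the columns $0$ and $L$, and that $n=0$ on the vertical edges of those columns. Let $k(n)$ be the sum of $n$ along the bottom row of horizontal edges. Define
\[
Z_{a,b}:=\sum_{\substack{\curl n=\delta_a-\delta_b\\ k(n)=0}}
\exp\biggl(-\frac\beta2\sum_e\bigl(n_e+(\nabla d)_e\bigr)^2\biggr),
\]
and let $Z$ be the same sum with $\curl n=0$. Thus $Z$ is the partition function of the elastic model with height zero on both clamped sides.

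The plaquettes form rows numbered $1,\ldots,L-1$. A dislocation near a free side is cheap for trivial reasons, so we stay away from those sides. Put $m=\lfloor L/8\rfloor$. Let $\mathcal P_L$ be the set of ordered pairs of plaquettes that lie in the rows $m,\ldots,L-m$ and are at distance at least $L/2$ from each other. Set
\[
\Xi_L:=\sum_{(a,b)\in\mathcal P_L}\frac{Z_{a,b}}{Z}.
\]
The core energy only multiplies this ratio by $e^{-2\beta E_c}$. So the elastic phase fails the test, for every $E_c$, if $\Xi_L\to\infty$.

For a fixed pair in the bulk, the mean of $\log(Z_{a,b}/Z)$ is $-\frac{\beta}{2\pi}\log L+O(1)$; see \eqref{sts} below. There are of order $L^4$ pairs, which suggests that $\Xi_L\approx L^{4-\beta/2\pi}$ and that dislocations are bound when $\beta>8\pi$. This estimate is wrong at low temperature.

\begin{thm}\label{pair}
For all $\beta>0$, $L\ge 8$ and $s\ge0$,
\[
\pp\bigl(\Xi_L<\lfloor L/8\rfloor^2e^{-(\beta+2)s}\bigr)\le 10\,e^{-s/8}.
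\]
In particular, for every $\beta$ and $\epsilon>0$, we have $\Xi_L\ge L^{2-\epsilon}$ with probability tending to one.
\end{thm}

It follows that the best pair in $\mathcal P_L$ costs free energy at most $(2+o(1))\beta^{-1}\log L$. At low temperature this is far below the mean cost $\frac1{2\pi}\log L$. The mechanism is the one described in \cite{zlf}: a pair of dislocations can be placed at the ends of a piece of a cheap domain wall.

\subsection{Exponential decay with any number of dislocations}
Theorem \ref{pair} says that the elastic phase is unstable. The next result describes what replaces it. It holds for every substrate, and we state it in a form that covers general boundary conditions.

Let $\me$ be a finite set of edges. Let $F$ be a finite set of plaquettes such that each edge of $\me$ borders at least one plaquette of $F$. Given $b\in\rr^\me$ and $z\in\rr^F$, consider the probability measure on $n\in\zz^\me$ proportional to
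\begin{equation}\label{general}
\exp\biggl(-\frac\beta2\sum_{e\in\me}(n_e-b_e)^2-\beta E_c\sum_{a\in F}\bigl((\curl n)_a-z_a\bigr)^2\biggr),
\end{equation}
where $n$ is extended by zero. We write $\av\cdot$ and $\cov$ for averages and covariances under this measure. The distance between two edges is the $\ell^\infty$ distance between their midpoints.

\begin{thm}\label{decay}
There are $C,c>0$, depending only on $\beta$ and $E_c$, such that the following holds for all $\me,F,b,z$. If $f$ and $g$ are functions bounded by $1$ that depend on the edges in $A$ and in $B$ respectively, then
\[
|\cov(f,g)|\le C|A|e^{-c\dist(A,B)}.
\]
The same bound holds if $f=n_e$ with $A=\{e\}$, or $g=n_{e'}$ with $B=\{e'\}$, or both.
\end{thm}

Call a Gibbs state on $\zz^2$ \emph{tempered} if $\sup_e\av{|n_e|}<\infty$.

\begin{cor}\label{unique}
For all $\beta,E_c\in(0,\infty)$ and every substrate, the Hamiltonian \eqref{ham} has exactly one tempered Gibbs state on $\zz^2$.
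\end{cor}

These statements are the analogs for \eqref{ham} of the absence of a phase transition in monomer-dimer systems \cite{hl,vdb}. Our proof is close in spirit to van den Berg's \cite{vdb}, with extra work needed because the fields are unbounded.

\subsection{Loss of stiffness}
Stiffness is measured by the cost of an imposed frustration. Work in the box $\{0,\ldots,L\}^2$ with free boundary conditions. Replace $\nabla d$ by $\nabla d+A$ in \eqref{ham}, where $A$ is a real function on edges. The disorder-averaged free energy
\[
\mathcal F:=-\frac1\beta\,\ee\log\sum_ne^{-\beta H(n)}
\]
depends on $A$ only through $\varrho=\curl A$, because a gradient can be absorbed into the substrate. One may think of $\varrho$ as a distribution of frozen test dislocations with arbitrary real charges.

In the elastic model, $n+\nabla d$ is a gradient, and an orthogonal decomposition of $A$ gives
\begin{equation}\label{coulomb}
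\mathcal F(\varrho)-\mathcal F(0)=\tfrac12\,\varrho\cdot\Delta^{-1}\varrho .
\end{equation}
Here $\Delta$ is the positive Dirichlet Laplacian on the plaquettes. So test dislocations interact logarithmically, with stiffness exactly $1$ at every temperature. Any finite core energy removes this interaction.

\begin{thm}\label{screen}
There are $C,c>0$, depending only on $\beta$ and $E_c$, such that for all $L$, all $\varrho$ and all plaquettes $a,b$,
\[
\biggl|\frac{\partial^2\mathcal F}{\partial\varrho_a\,\partial\varrho_b}(\varrho)\biggr|\le Ce^{-c|a-b|}
\qquad\text{and}\qquad
|\mathcal F(\varrho)-\mathcal F(0)|\le C\sum_a\varrho_a^2 .
\]
\end{thm}

Comparison with \eqref{coulomb} shows that the effective stiffness at wavelength $\ell$ is $O(\ell^{-2})$. This is Debye screening. In the ordinary two-dimensional Coulomb gas, screening fails at low temperature \cite{fs}; for recent results on screening at higher temperatures, see \cite{dl}. In the pinned medium it holds at all positive temperatures.

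\subsection{Open questions}
The theorems above settle the problem only for infinite pinning, elementary dislocations and positive temperature. We do not know how to do the following.
\begin{enumerate}
\item Treat a finite pinning strength, in particular the XY model in a weak random field.
\item Treat the case in which all Burgers charges are multiples of some $p\ge2$. This corresponds to a random $p$-fold anisotropy \cite{co}.
\item Make Theorems \ref{decay} and \ref{screen} uniform as $\beta\to\infty$. Our constants deteriorate in this limit.
\item Determine the correlation length as a function of $E_c$. Predictions can be found in \cite{zlf,lg}.
\end{enumerate}
Section \ref{sketch} outlines the arguments, and Section \ref{proofs} contains the proofs.

\section{Proof sketches}\label{sketch}

\subsection{Two replicas and their trails}
On the dual lattice, $n$ is an integer flow whose sources are the dislocations. Take two independent samples. Given their sum, the law of their difference does not involve the substrate. We represent the difference by closed trails, each of which can be reversed without changing the weight. Reversing only the part of a trail between $a$ and $b$ creates a pair of dislocations in each sample. This gives
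\[
\frac{Z_{a,b}Z_{b,a}}{Z^2}\asymp\bP(\text{some trail visits both $a$ and $b$}).
\]
The identity behind this estimate is a version, for Gaussian weights with arbitrary offsets, of the loop switching lemma of van Engelenburg and Lis \cite{el} for the XY model.

\subsection{The instability}
Apply the same estimate with the top and bottom of the sample in place of $a$ and $b$. The left side then measures the cost of inserting one domain wall of each sign. By statistical tilt symmetry \cite{svbo,hf}, the mean of this cost does not depend on $L$. So in a typical sample a trail crosses from top to bottom with probability bounded below. Such a trail visits of order $L^2$ pairs in $\mathcal P_L$.

\subsection{Decay and screening}
When dislocations are allowed, a trail may end at any plaquette. It does so with probability bounded below, unless the plaquette is crossed by unusually many trails. A superstability estimate shows that such plaquettes cannot fill most of any long path. Hence trails are short, and correlations decay.

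To obtain screening, we attach to each test dislocation a string running to the boundary. After averaging over the substrate, the position of the string is irrelevant. The strings of two test dislocations can therefore be drawn in opposite directions, where they barely interact.

\section{General results about integer flows and proofs}\label{proofs}

\subsection{A trail representation}\label{trails}
Let $G=(V,E)$ be a finite connected graph, possibly with parallel edges, with a reference direction on each edge. For $J\in\rr^E$, let $\partial J(v)$ be the outflow at $v$ minus the inflow. Given $r_e>0$ and $b_e\in\rr$, put
\[
W(J):=\exp\Bigl(-\sum_er_e(J_e-b_e)^2\Bigr),\qquad
Z(q):=\sum_{J\in\zz^E:\ \partial J=q}W(J).
\]
If $S=J^1+J^2$ and $u=J^1-J^2$, then
\begin{equation}\label{sumdiff}
W(J^1)W(J^2)=\exp\Bigl(-\frac12\sum_er_e(S_e-2b_e)^2\Bigr)\prod_ee^{-r_eu_e^2/2}.
\end{equation}
The first lemma writes each of the last factors as a mixture of binomial coefficients. A binomial coefficient with a non-integer or out-of-range lower entry is taken to be zero.

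\begin{lmm}\label{binom}
For each $r>0$ there are numbers $a_N(r)>0$, $N\ge0$, such that $\sum_Na_N(r)x^N$ converges for all $x$, and
\[
e^{-ru^2/2}=\sum_{N\ge0}a_N(r)\binom{N}{(N+u)/2}\qquad\text{for all }u\in\zz .
\]
\end{lmm}
\begin{proof}
Let $\omega=e^{-2r}$. Jacobi's triple product identity gives
\begin{align*}
\sum_{u\text{ even}}e^{-ru^2/2}\zeta^u&=\prod_{j\ge1}(1-\omega^{2j})(1+\omega^{2j-1}\zeta^2)(1+\omega^{2j-1}\zeta^{-2}),\\
\sum_{u\text{ odd}}e^{-ru^2/2}\zeta^u&=\omega^{1/4}(\zeta+\zeta^{-1})\prod_{j\ge1}(1-\omega^{2j})(1+\omega^{2j}\zeta^2)(1+\omega^{2j}\zeta^{-2}).
\end{align*}
Now $(1+p\zeta^2)(1+p\zeta^{-2})=(1-p)^2+px^2$, where $x=\zeta+\zeta^{-1}$. So the first product is an even entire function of $x$ whose even coefficients are all positive. The second is an odd entire function whose odd coefficients are all positive. Let $a_N(r)$ be the coefficients of their sum, and compare powers of $\zeta$.
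\end{proof}

For $N\in\zz_{\ge0}^E$, let $G_N$ be the graph in which each edge $e$ is replaced by $N_e$ labelled copies. For an orientation $o$ of $G_N$, let $u(o)_e$ be the number of forward copies of $e$ minus the number of backward copies. For $N\equiv S\pmod2$, define
\[
w(S,N):=\exp\Bigl(-\frac12\sum_er_e(S_e-2b_e)^2\Bigr)\prod_ea_{N_e}(r_e).
\]
By \eqref{sumdiff} and Lemma \ref{binom},
\begin{equation}\label{expand}
Z(q)Z(-q)=\sum_{S:\,\partial S=0}\ \sum_{N\equiv S}w(S,N)\,\#\{o:\partial u(o)=2q\}.
\end{equation}
All degrees in the graphs $G_N$ that occur here are even.

Let $\bP$ be the probability measure proportional to $w(S,N)$ on the triples $(S,N,o)$ with $\partial S=0$, $N\equiv S$ and $\partial u(o)=0$. We denote its expectation by $\bE$. Under $\bP$, the flows $J^1=(S+u)/2$ and $J^2=(S-u)/2$ are independent, each with law $W(J)/Z(0)$ on $\{\partial J=0\}$.

Enlarge the probability space by choosing, independently at each vertex, a uniformly random bijection between incoming and outgoing half-edges. These pairings decompose $G_N$ into closed \emph{trails}. We write $a\leftrightarrow b$ if some trail visits both $a$ and $b$.

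For $\Gamma\subseteq V$, cut the trails at each visit to $\Gamma$, and call the pieces \emph{$\Gamma$-strands}. A strand either has both ends in $\Gamma$ or is a closed trail avoiding $\Gamma$. The number of bijections at a vertex $v$ is $(\deg v/2)!$, which does not depend on $o$. This has the following consequence.
\begin{quote}
$(*)$ Given $S$, $N$ and the undirected $\Gamma$-strands, the directions of the strands are uniform among all choices for which $\partial u=0$ on $\Gamma$.
\end{quote}

\begin{lmm}\label{cut}
Let $a\ne b$ be vertices, and let $D$ be the number of $\{a,b\}$-strands with one end at $a$ and the other at $b$. Then
\[
\frac{Z(\delta_a-\delta_b)Z(\delta_b-\delta_a)}{Z(0)^2}=\bE\biggl(\frac{D}{D+2}\biggr).
\]
In particular, the left side lies between $\frac12\bP(a\leftrightarrow b)$ and $\bP(a\leftrightarrow b)$.
\end{lmm}
\begin{proof}
Fix $S$ and $N$. For $j\in\{0,1\}$, let $O_j$ be the number of orientations with $\partial u=2j(\delta_a-\delta_b)$. Let $\pi$ range over all ways of pairing the half-edges at each vertex outside $\{a,b\}$. Each $\pi$ determines undirected strands, of which $D(\pi)$ join $a$ to $b$ and $R(\pi)$ do not. The number $D(\pi)$ is even because $\deg a$ is even.

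Count the pairs $(o,\pi)$ in which $\pi$ matches incoming half-edges with outgoing ones. This gives
\[
O_j\prod_{v\ne a,b}(\deg v/2)!=\sum_\pi2^{R(\pi)}\binom{D(\pi)}{D(\pi)/2+j}.
\]
The binomial coefficient for $j=1$ is $D/(D+2)$ times the one for $j=0$. Multiply by $w(S,N)/\prod_{v\ne a,b}(\deg v/2)!$, sum over $S$ and $N$, and use \eqref{expand} to obtain the identity. For the last assertion, note that $D\ge2$ if $a\leftrightarrow b$, and $D=0$ otherwise.
\end{proof}

\subsection{The cost of two opposite walls}
In this subsection $r_e=\beta/2$ for all $e$. Let $\mh=\{x\in\rr^E:\partial x=0\}$ and $\Lambda=\mh\cap\zz^E$. Assume that $b$ is a random element of $\mh$ whose class in $\mh/\Lambda$ is uniform. Each $Z(q)$ is a $\Lambda$-periodic function of $b$.

Let $i_q$ be the electrical flow with $\partial i_q=q$, that is, the one orthogonal to $\mh$. Any fixed integer flow with divergence $q$ can be written as $i_q+v$ with $v\in\mh$. For $J\in\Lambda$,
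\[
|i_q+v+J-b|^2=|i_q|^2+|J-(b-v)|^2 .
\]
Since $b-v$ is again uniform modulo $\Lambda$, we obtain the tilt symmetry
\begin{equation}\label{sts}
\ee\log\frac{Z(q)}{Z(0)}=-\frac\beta2|i_q|^2 .
\end{equation}
For $q=\delta_a-\delta_b$, the number $|i_q|^2$ is the effective resistance between $a$ and $b$.

\begin{lmm}\label{gap}
Let $v_0,v_1$ be vertices at effective resistance $R$. Put $q=\delta_{v_0}-\delta_{v_1}$ and
\[
Y:=-\log\frac{Z(q)Z(-q)}{Z(0)^2}.
\]
Then $\pp(Y\ge(\beta R+2)s)\le10e^{-s/8}$ for all $s\ge0$.
\end{lmm}
\begin{proof}
Lemma \ref{cut} gives $Y\ge0$, and \eqref{sts} gives $\ee Y=\beta R$. We improve on Markov's inequality by a convexity argument. For $x\in\mh$ and $j\in\{-1,0,1\}$, let
\[
\Theta_j(x):=\sum_{J\in\zz^E:\ \partial J=jq}\exp\Bigl(-\beta\,x\cdot J-\frac\beta2|J|^2\Bigr).
\]
If $x\in\Lambda-b$, then $Z(jq)=e^{-\beta|x|^2/2}\Theta_j(x)$. In particular, $\sum_{x\in\Lambda-b}1/\Theta_0(x)=1$. Normalize Lebesgue measure on $\mh$ so that $\Lambda$ has covolume one. Then every nonnegative $\Lambda$-periodic function $\varphi$ satisfies
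\[
\ee\,\varphi(b)=\int_\mh\frac{\varphi(-x)}{\Theta_0(x)}\,dx .
\]
It follows, after a shift of the variable $y$, that
\[
g(t):=\int_\mh\int_\rr\frac{dy\,dx}{\Theta_0(x)+e^{t/2+y}\Theta_1(x)+e^{t/2-y}\Theta_{-1}(x)}=\ee\,\kappa(Y-t),
\]
where
\[
\kappa(\tau):=\int_\rr\frac{dy}{1+2e^{-\tau/2}\cosh y}.
\]
The denominator in the definition of $g$ is a sum of exponentials of affine functions of $(x,y,t)$, so it is log-convex. By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{prekopa}, $g$ is log-concave.

Let $\tau\ge0$. The integrand in $\kappa(\tau)$ is at most $\min\{1,e^{\tau/2-|y|}\}$, so $\kappa(\tau)\le\tau+2$. With $\zeta(y)=2e^{-\tau/2}\cosh y$, we also have
\[
\kappa'(\tau)=\frac12\int_\rr\frac{\zeta}{(1+\zeta)^2}\,dy\ge\frac{2e}{(1+2e)^2}\ge\frac18 .
\]
Here we used that $\zeta(0)\le2$ and that $\log\zeta$ is even, unbounded and $1$-Lipschitz, so that $\zeta\in[2,2e]$ on a set of measure at least $2$.

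Put $B=\beta R+2$. Then $g(0)\le B$ and $g'(0)\le-1/8$. Log-concavity gives $g(t)\le Be^{-t/(8B)}$ for $t\ge0$. Since $\kappa$ is increasing and $\kappa(B)\ge B/8$,
\[
\pp(Y\ge t+B)\le8e^{-t/(8B)}.
\]
For $s\ge1$, take $t=(s-1)B$. For $s<1$ the claim is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{pair}}
Let $G$ be the dual graph of the clamped square. Its vertices are the plaquettes, together with a vertex $v_0$ for the region below the square and a vertex $v_1$ for the region above it. There is one dual edge for each edge of the square other than the vertical edges of the two clamped columns. Direct the dual of $e$ from the left of $e$ to its right, and let it carry the flow $J_e=n_e$. Then $\partial J=\curl n$ at the plaquettes, and $\partial J(v_0)=-k(n)$.

Take $r_e=\beta/2$ and $b=-\nabla d$. With these choices, $Z=Z(0)$ and $Z_{a,b}=Z(\delta_a-\delta_b)$. The space $\mh$ consists of the gradients of functions that vanish on the clamped columns, and $\Lambda$ consists of the gradients of the integer-valued ones. So $b$ is uniform modulo $\Lambda$.

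The vertices $v_0$ and $v_1$ are joined by $L$ disjoint columns of $L$ edges each. The flow that sends $1/L$ along each column is a potential flow. Hence the effective resistance between $v_0$ and $v_1$ is $1$. Let $Y$ be as in Lemma \ref{gap}. By Lemma \ref{cut},
\[
\bP(v_0\leftrightarrow v_1)\ge e^{-Y}.
\]
A trail that visits $v_0$ and $v_1$ visits every row of plaquettes. Choose one of its plaquettes in each of the rows $m,\ldots,2m-1$ and in each of the rows $L-2m+1,\ldots,L-m$. This produces $m^2$ distinct unordered pairs from $\mathcal P_L$ that lie on a common trail. Therefore, summing over unordered pairs,
\[
\sum_{\{a,b\}}\bP(a\leftrightarrow b)\ge m^2e^{-Y}.
\]
On the other hand, Lemma \ref{cut} gives
\[
\frac{Z_{a,b}+Z_{b,a}}{Z}\ge\frac{2\sqrt{Z_{a,b}Z_{b,a}}}{Z}\ge\sqrt{2\,\bP(a\leftrightarrow b)}\ge\bP(a\leftrightarrow b).
\]
So $\Xi_L\ge m^2e^{-Y}$, and Lemma \ref{gap} with $R=1$ finishes the proof. \qed

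\subsection{Strands are short when dislocations are allowed}
We turn to the measure \eqref{general}. From now on, $C$ and $c$ denote positive constants that depend only on $\beta$ and $E_c$.

Let $G$ have vertex set $F\cup\{\star\}$, where $\star$ stands for all plaquettes outside $F$. Its edges are of two kinds.
\begin{itemize}
\item The \emph{lattice edges} are the duals of the edges $e\in\me$. They carry the flow $n_e$, and have $r_e=\beta/2$ and offset $b_e$.
\item For each $a\in F$ there is a \emph{core edge} from $\star$ to $a$. It carries the flow $(\curl n)_a$, and has $r=\beta E_c$ and offset $z_a$.
\end{itemize}
This identifies \eqref{general} with the law $W(J)/Z(0)$ on divergence-free integer flows. We use the measure $\bP$ of Subsection \ref{trails}, and `strand' now means $\{\star\}$-strand.

We first control the multiplicities $N_e$. The argument is a simple form of Ruelle's superstability estimate \cite{ruelle}.

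\begin{lmm}\label{tail}
For every $e\in\me$, we have $\bE u_e^4\le C$ and $\bE N_e\le C$. Moreover, there is $K_1=K_1(\beta,E_c)$ such that for every nonempty $A\subseteq\me$,
\[
\bP\Bigl(\sum_{e\in A}N_e\ge K_1|A|\Bigr)\le2e^{-4|A|}.
\]
\end{lmm}
\begin{proof}
Condition on $S$, and let $\sigma\in\{0,1\}^\me$ be its parity on the lattice edges. By \eqref{sumdiff}, the restriction of $u$ to the lattice edges takes values in $\sigma+2\zz^\me$, with weight $e^{-u\cdot Mu}$, where
\[
u\cdot Mu=\frac\beta4\sum_{e\in\me}u_e^2+\frac{\beta E_c}2\sum_{a\in F}(\curl u)_a^2 .
\]
The eigenvalues of $M$ lie between $\alpha:=\beta/4$ and $\gamma:=\beta/4+4\beta E_c$. Call two edges adjacent if they border a common plaquette. Then $M$ couples only adjacent edges.

Let $A_j$ be the set of edges of $\me$ within $j$ adjacency steps of $A$, so that $|A_j|\le C(j+1)^2|A|$. Put $Q_j=\sum_{e\in A_j}u_e^2$ and $\epsilon=\alpha/(12\gamma)$.

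Suppose that $Q_0\ge K|A|$. Let $j$ be the largest integer for which $Q_j\ge K|A|(1+\epsilon)^j$. By maximality, $Q_{j+2}-Q_j\le3\epsilon Q_j$. Let $u'$ be equal to $\sigma$ on $A_{j+1}$ and to $u$ elsewhere. The cross terms between $A_{j+1}$ and its complement involve only edges of $A_{j+2}\setminus A_j$. Therefore
\begin{align*}
u\cdot Mu-u'\cdot Mu'&\ge\alpha Q_{j+1}-2\gamma(Q_{j+2}-Q_j)-2\gamma|A_{j+1}|\\
&\ge\frac\alpha2Q_{j+1}-2\gamma|A_{j+1}| .
\end{align*}
Given the values outside $A_{j+1}$, the conditional probability of $u$ is at most $e^{-(u\cdot Mu-u'\cdot Mu')}$. Sum over the values on $A_{j+1}$, and then over $j$, to get
\[
\bP(Q_0\ge K|A|)\le\sum_{j\ge0}\exp\Bigl(-\frac\alpha4K|A|(1+\epsilon)^j+C(j+2)^2|A|\Bigr).
\]
For all $K\ge C$, the right side is at most $e^{-cK|A|}$. Taking $A=\{e\}$ gives the bound on $\bE u_e^4$.

Given $S$ and $u$, the $N_e$ are independent, with
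\begin{equation}\label{Nlaw}
\bP(N_e=N\mid S,u)=e^{r_eu_e^2/2}\,a_N(r_e)\binom N{(N+u_e)/2}.
\end{equation}
By Lemma \ref{binom}, $\bE(e^{N_e}\mid S,u)\le Ce^{\beta u_e^2/4}$ for lattice edges. Jensen's inequality now gives $\bE N_e\le C$. Markov's inequality gives
\[
\bP\Bigl(\sum_{e\in A}N_e\ge K_1|A|\Bigr)\le e^{-cK|A|}+e^{(-K_1+C+\beta K/4)|A|}.
\]
Choose first $K$ and then $K_1$ large.
\end{proof}

\begin{lmm}\label{short}
For each $e\in\me$ and $\ell\ge0$, the probability that some strand contains both a copy of $e$ and a copy of a lattice edge at distance at least $\ell$ from $e$ is at most $Ce^{-c\ell}$.
\end{lmm}
\begin{proof}
We may assume that $\ell$ is an integer and $\ell\ge2$. The \emph{load} of a plaquette $a\in F$ is the sum of $N_{e'}$ over the lattice edges at $a$. Call $a$ \emph{light} if its load is at most $K_2:=16K_1$, where we take $K_1$ to be an integer.

Consider a self-avoiding path of $\ell$ plaquettes of $F$, joined by lattice edges, that starts at a plaquette bordering $e$. There are at most $2\cdot4^\ell$ such paths. For each of them, the set $A$ of lattice edges at its plaquettes satisfies $\ell/2\le|A|\le4\ell$. If $\sum_{e'\in A}N_{e'}<K_1|A|$, then the total load of the path is less than $8K_1\ell$, so at least $\ell/2$ of its plaquettes are light. Let $\mathcal G$ be the event that every such path contains at least $\ell/2$ light plaquettes. By Lemma \ref{tail},
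\[
\bP(\mathcal G^c)\le4\,(4e^{-2})^\ell .
\]

Condition on $S$ and on the numbers and directions of the copies of all lattice edges. This determines $\mathcal G$, and it determines the value of $u$ on every core edge. What remains at a plaquette $a$ is the set of directed copies of its core edge, together with the pairing at $a$. These data are conditionally independent for different plaquettes.

Suppose that $a$ is light, and let $u_a$ be the value of $u$ on its core edge. Then $|u_a|\le K_2$. By \eqref{Nlaw} and the positivity of the $a_N$, the core edge has exactly $|u_a|+2$ copies with conditional probability at least $c$. In that case it has a copy in each direction, and $a$ has at most $K_2+1$ outgoing half-edges. So any specified lattice half-edge at $a$ is paired with a core half-edge with conditional probability at least $\delta:=c/(K_2+1)$.

Now follow the strand through a given copy of $e$, in one of the two directions. Reveal the data at each plaquette when it is first visited. At the first visit to a light plaquette, the strand ends with conditional probability at least $\delta$. If the strand reaches an edge at distance $\ell$ from $e$, then the plaquettes it has passed through contain a path of the kind considered above. On $\mathcal G$, it has therefore survived at least $\ell/2$ first visits to light plaquettes. Summing over the copies of $e$ and the two directions, the probability in question is at most
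\[
\bP(\mathcal G^c)+2\,(\bE N_e)(1-\delta)^{\ell/2}\le Ce^{-c\ell}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{decay} and Corollary \ref{unique}}
Write $f^i=f(J^i)$ and $g^i=g(J^i)$, so that
\[
2\cov(f,g)=\bE\bigl((f^1-f^2)(g^1-g^2)\bigr).
\]
Let $\mathcal C$ be the event that some strand contains a copy of an edge of $A$ and a copy of an edge of $B$. Every choice of directions of the strands is balanced at $\star$. So by $(*)$, the directions are conditionally independent and uniform.

Outside $\mathcal C$, reverse all strands that contain a copy of an edge of $A$. This is a measure-preserving involution. It exchanges $J^1$ and $J^2$ on $A$ and leaves both unchanged on $B$. Hence the complement of $\mathcal C$ contributes nothing to the expectation above, and
\[
2|\cov(f,g)|\le\|f^1-f^2\|_4\,\|g^1-g^2\|_4\,\bP(\mathcal C)^{1/2}.
\]
In each case of the theorem the two norms are at most $C$, either by boundedness or by Lemma \ref{tail}. By Lemma \ref{short}, $\bP(\mathcal C)\le C|A|e^{-c\dist(A,B)}$. This proves Theorem \ref{decay}.

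For the corollary, let $\me$ be the edge set of a large box, and let $F$ be the set of all plaquettes that border it. The Gibbs measure $\av\cdot^\tau$ with boundary condition $\tau$ outside $\me$ is \eqref{general} with $b=-\nabla d$ and $z=-\curl\tau$. Here $\tau$ is extended by zero on $\me$. Note that
\[
\frac{\partial\av f}{\partial z_a}=2\beta E_c\cov\bigl(f,(\curl n)_a\bigr),\qquad
\frac{\partial\av f}{\partial b_e}=\beta\cov(f,n_e).
\]
Let $f$ be bounded by $1$ and depend on the edges in $A$. Interpolating linearly in $z$ and using Theorem \ref{decay}, we get
\[
|\av f^\tau-\av f^0|\le C|A|\sum_e|\tau_e|e^{-c\dist(e,A)},
\]
where the sum runs over the edges outside $\me$ that border a plaquette of $F$. Average this over $\tau$ drawn from a tempered Gibbs state, and let the box grow. The right side tends to zero, so that state is the limit of the measures $\av\cdot^0$. This proves uniqueness.

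For existence, take $\tau=0$. Theorem \ref{decay} bounds the variance of $n_e$ uniformly. The mean of $n_e$ vanishes when $b=0$, by symmetry. Since $|(\nabla d)_e|\le1$, interpolation in $b$ bounds the mean uniformly as well. So the measures $\av\cdot^0$ are tight. The interaction has finite range and the fields are discrete, so any subsequential limit is a Gibbs state, and it is tempered. \qed

\subsection{Proof of Theorem \ref{screen}}
The model is \eqref{general} with $\me$ and $F$ the edges and plaquettes of the box, $b=-\nabla d-A$ and $z=0$. Let $\Phi(A)$ be its averaged free energy, regarded as a function of $A$.

Suppose that $\curl A=\curl A'$. Then $A'-A=\nabla\psi$ for some real function $\psi$. The partition function depends on $d$ only modulo $1$, and $d+\psi$ has the same law as $d$ modulo $1$. So $\Phi(A)=\Phi(A')$. Thus $\Phi(A)=\mathcal F(\curl A)$, as claimed in the introduction.

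Differentiating twice and using Theorem \ref{decay}, we obtain, for all $A$,
\begin{equation}\label{hess}
\biggl|\frac{\partial^2\Phi}{\partial A_e\,\partial A_{e'}}\biggr|
=\bigl|1_{\{e=e'\}}-\beta\,\ee\cov(n_e,n_{e'})\bigr|\le Ce^{-c\dist(e,e')}.
\end{equation}
For a plaquette $a$, let $\chi_a$ be the unit flow along any dual path from $a$ to the exterior of the box. Then $\curl\chi_a=\delta_a$ on $F$. Consequently, whichever paths are chosen,
\[
\frac{\partial^2\mathcal F}{\partial\varrho_a\,\partial\varrho_b}
=\sum_{e,e'}\chi_a(e)\chi_b(e')\frac{\partial^2\Phi}{\partial A_e\,\partial A_{e'}}.
\]
Let $\ell=|a-b|_\infty$. By symmetry we may assume that $b$ lies $\ell$ columns to the right of $a$, where $\ell=0$ is allowed. Take the path from $a$ straight to the left and the path from $b$ straight to the right. The $i$th edge of the first path and the $j$th edge of the second are at distance at least $\ell+i+j-1$. By \eqref{hess},
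\[
\biggl|\frac{\partial^2\mathcal F}{\partial\varrho_a\,\partial\varrho_b}\biggr|
\le C\sum_{i,j\ge1}e^{-c(\ell+i+j-1)}\le Ce^{-c\ell}.
\]
This is the first assertion. It shows that the Hessian of $\mathcal F$ has operator norm at most $C$ everywhere. The symmetry $(n,d,A)\mapsto(-n,-d,-A)$ shows that $\mathcal F$ is even, so its gradient vanishes at $0$. The second assertion follows from Taylor's formula. \qed

\begin{thebibliography}{99}
\bibitem{aw} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} \textbf{130} (1990), 489--528.
\bibitem{vdb} J. van den Berg, On the absence of phase transition in the monomer-dimer model, in \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999, 185--195.
\bibitem{co} J. L. Cardy and S. Ostlund, Random symmetry-breaking fields and the XY model, \emph{Phys. Rev. B} \textbf{25} (1982), 6899--6909.
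\bibitem{dl} L. D'Alimonte and P. Lammers, Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas, arXiv:2603.28734.
\bibitem{dhp} P. Dario, M. Harel and R. Peled, Quantitative disorder effects in low-dimensional spin systems, \emph{Comm. Math. Phys.} \textbf{405} (2024).
\bibitem{el} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} \textbf{399} (2023), 85--104.
\bibitem{fs} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} \textbf{81} (1981), 527--602.
\bibitem{gs} C. Garban and A. Sep\'ulveda, Statistical reconstruction of the Gaussian free field and KT transition, arXiv:2002.12284.
\bibitem{gl} T. Giamarchi and P. Le Doussal, Elastic theory of flux lattices in the presence of weak disorder, \emph{Phys. Rev. B} \textbf{52} (1995), 1242--1270.
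\bibitem{hl} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} \textbf{25} (1972), 190--232.
\bibitem{hf} T. Hwa and D. S. Fisher, Vortex glass phase and universal susceptibility variations in planar arrays of flux lines, \emph{Phys. Rev. Lett.} \textbf{72} (1994), 2466--2469.
\bibitem{kt} J. M. Kosterlitz and D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, \emph{J. Phys. C} \textbf{6} (1973), 1181--1203.
\bibitem{lg} P. Le Doussal and T. Giamarchi, Dislocations and Bragg glasses in two dimensions, \emph{Physica C} \textbf{331} (2000), 233--240.
\bibitem{middleton} A. A. Middleton, Disorder-induced topological defects in a $d=2$ elastic medium at zero temperature, \emph{Phys. Rev. B} \textbf{61} (2000), 14787--14790.
\bibitem{nattermann} T. Nattermann, Scaling approach to pinning: charge density waves and giant flux creep in superconductors, \emph{Phys. Rev. Lett.} \textbf{64} (1990), 2454--2457.
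\bibitem{pr} F. O. Pfeiffer and H. Rieger, Dislocations in the ground state of the solid-on-solid model on a disordered substrate, \emph{J. Phys. A} \textbf{33} (2000), 2489--2502.
\bibitem{prekopa} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} \textbf{34} (1973), 335--343.
\bibitem{ruelle} D. Ruelle, Probability estimates for continuous spin systems, \emph{Comm. Math. Phys.} \textbf{50} (1976), 189--194.
\bibitem{svbo} U. Schulz, J. Villain, E. Br\'ezin and H. Orland, Thermal fluctuations in some random field models, \emph{J. Stat. Phys.} \textbf{51} (1988), 1--27.
\bibitem{td} J. Toner and D. P. DiVincenzo, Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder, \emph{Phys. Rev. B} \textbf{41} (1990), 632--650.
\bibitem{zlf} C. Zeng, P. L. Leath and D. S. Fisher, Absence of two-dimensional Bragg glasses, \emph{Phys. Rev. Lett.} \textbf{82} (1999), 1935--1938.
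\end{thebibliography}
\end{document}
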